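\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,url}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\KD}{\textsc{$K_4$-minor cover}}
\newcommand{\FD}{\textsc{$\F$-minor cover}}
\newcommand{\FC}{\textsc{$\F$-minor compression}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{branching}{Branching Rule}
\newenvironment{proofof}{\noindent\textit{Proof of claim. }}{\hfill$\Diamond$\medskip}
\newenvironment{reminder}[1]{\medskip\noindent\textbf{Reminder of #1.}\ \itshape}{\par\medskip}

\begin{document}

\title{\textbf{A subexponential FPT algorithm for the \KD{} problem\\ and its planar generalizations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the \KD{} problem we must delete at most $k$ vertices from an $n$-vertex graph so that no $K_4$ minor remains. Kim, Paul and Philip solved it in time $2^{O(k)}\cdot n^{O(1)}$. This bound was later extended to \FD{} for every finite family $\F$ that contains a planar graph, and it was considered optimal because of the Exponential Time Hypothesis (ETH). We give a deterministic algorithm that runs in time
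\[
2^{O(k(\log\log k)^2/(\log k)^{1/12})}\cdot n^{O(1)}=2^{o(k)}\cdot n^{O(1)}
\]
for every such family. This covers \KD{}, \textsc{Outerplanar Vertex Deletion}, and \textsc{Treewidth-$t$ Vertex Deletion} for each fixed $t$. The algorithm calls, as a black box, the network contraction theorem from the October 2026 refutation of ETH. Our contribution is the reduction to that theorem. It consists of a sparsification theorem for treewidth modulators and an encoding of $\F$-minor-freeness with doubly logarithmic overhead.
\end{abstract}

\section{Introduction}

Let $\F$ be a finite set of graphs. An \emph{$\F$-minor cover} of a graph $G$ is a vertex set $X$ such that no member of $\F$ is a minor of $G-X$. The \FD{} problem asks for such a set of size at most $k$, the parameter. The families $\{K_2\}$ and $\{K_3\}$ give \textsc{Vertex Cover} and \textsc{Feedback Vertex Set}. These are the cases $t=0$ and $t=1$ of \textsc{Treewidth-$t$ Vertex Deletion}, and \KD{} is the case $t=2$. In all these examples $\F$ contains a planar graph, which is exactly the condition under which $\F$-minor-free graphs have bounded treewidth~\cite{RS86}.

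Kim, Paul and Philip~\cite{KPP} proved that \KD{} can be solved in $2^{O(k)}\cdot n^{O(1)}$ time. Fomin, Lokshtanov, Misra and Saurabh~\cite{FLMS} obtained a single-exponential bound for all families of connected graphs that include a planar one, and Kim et al.~\cite{KLP} removed the connectivity requirement. W{\l}odarczyk~\cite{Wlo} treated vertex weights. Under ETH the dependence on $k$ cannot be improved to $2^{o(k)}$~\cite{IPZ}, so its order of growth appeared to be settled.

In October 2026, preprints of OpenAI~\cite{OpenAI} and of Claude (Anthropic)~\cite{Claude} gave subexponential algorithms for \textsc{3-SAT}, contradicting ETH. From these, Kundu, Panolan, Saurabh, Xue and Zehavi~\cite{KPSXZ} derived subexponential parameterized algorithms for several problems, among them \textsc{Vertex Cover} and \textsc{$d$-Hitting Set}. For \textsc{Feedback Vertex Set} they state a randomized bound of $2^{O(k(\log\log k)^{3/19}/(\log k)^{1/38})}\cdot n^{O(1)}$, and they refer to a companion paper for its proof and for a deterministic variant. Tsur~\cite{Tsur} handled deletion to some classes of forests, and Wu and Wang~\cite{WW} counted feedback vertex sets in time $2^{o(n)}$.

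Such transfers are not automatic. The new algorithms save only a factor of about $\sqrt{\log n}$ in the exponent, whereas the natural encoding of a global property loses a factor of $\log n$ (see~\cite{Gaspers}). For forests, this loss is avoided in~\cite{KPSXZ,WW} by counting arguments. We know of no analogous argument for treewidth two, and of no earlier $2^{o(k)}\cdot n^{O(1)}$ algorithm on general graphs for any $t\geq 2$. We prove the following.

\begin{theorem}\label{th:main}
Let $\F$ be a fixed finite family that contains a planar graph, for instance $\F=\{K_4\}$. Then \FD{} can be solved deterministically in time
$2^{O(k(\log\log k)^2/(\log k)^{1/12})}\cdot n^{O(1)}$.
\end{theorem}

The exponent $1/12$ does not depend on $\F$, and for $\F=\{K_3\}$ the theorem also improves the bound quoted above. The proof uses one result from the refutation of ETH, namely~\cite[Theorem~D.1]{OpenAI}, stated below as Theorem~\ref{th:network}. That result comes from a recent preprint and is not reproved here. It enters only through Lemma~\ref{lem:system}.

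As in~\cite{KPP}, we start with iterative compression. We cannot afford the usual guess of how the new solution meets the old one, and three ingredients replace it.
First, a branching procedure with $2^{o(k)}$ outcomes leaves a graph made of slightly more than $k$ protrusions. It combines a questioning strategy in the style of the Kleitman--Winston container method~\cite{KW} with the bag marking and near-protrusions of~\cite{FLMS,KLP}. (Koana, Kumabe and Nederlof~\cite{KKN} have combined containers with the new algorithms for \textsc{Set Cover} with bounded sets and for \textsc{Hamiltonicity}.)
Second, each protrusion is replaced by a menu of small graphs. The menu is computed by dynamic programming over representatives, as in Baste, Sau and Thilikos~\cite{BST}.
Third, we certify that the graph assembled from the menus is $\F$-minor-free. The certificate is a balanced recursive decomposition, a standard tool of parallel algorithms~\cite{BH}, whose small pieces are described by relative addresses. It costs $O((\log\log k)^2)$ bits per vertex instead of $\log k$.

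\section{Notation and preliminaries}

Graphs are finite, simple and undirected, and logarithms are binary. We write $e(H)$ for the number of edges of $H$, and $N(K)$ for the set of vertices outside $K$ with a neighbor in $K$. The family $\F$ is fixed, consists of graphs with at least one vertex, and contains a planar graph. Hidden constants may depend on $\F$. Proofs of statements marked $\star$ are in the appendix.

\smallskip\noindent\textbf{Minors and treewidth.}
Let $\G$ be the class of $\F$-minor-free graphs. Fix $t\geq 1$ such that all graphs in $\G$ have treewidth at most $t$~\cite{RS86}. For $\F=\{K_4\}$ we can take $t=2$. Membership in $\G$ can be tested in polynomial time.

We use the following standard facts about a graph $R$ of treewidth at most $t$ (see~\cite[Chapter~7]{book}). Its minors have treewidth at most $t$. It has at most $t|V(R)|$ edges and no $K_{t+2}$ minor. A rooted binary tree decomposition of width at most $t$ can be found in polynomial time. Every $A\subseteq V(R)$ has a \emph{balanced separator}: a set $C$ of at most $t+1$ vertices such that each component of $R-C$ contains at most $|A|/2$ vertices of $A$. The next lemma is also standard.

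\begin{lemma}[$\star$]\label{lem:lca}
Let $R$ be given with a rooted binary tree decomposition of width at most $t$.
\begin{enumerate}
\item[(a)] Given $m$ nodes, one can find in polynomial time a set $Y$ of at most $(2t+2)m$ vertices that contains their bags, and a partition of $V(R)\setminus Y$ into at most $4m+1$ sets $Q$, each with $N(Q)\subseteq Y$ and $|N(Q)|\leq 2t+2$.
\item[(b)] For every $A\subseteq V(R)$, the components of $R-A$ have $O(|A|+1)$ distinct neighborhoods.
\end{enumerate}
\end{lemma}

\noindent\textbf{Boundaried graphs and types.}
A \emph{boundaried graph} is a pair $(R,B)$ with $B\subseteq V(R)$. The vertices outside $B$ form its \emph{interior} and may be renamed freely. We write $(R,B)\equiv(R',B)$ if
\[
R\cup J\in\G\iff R'\cup J\in\G
\]
for every graph $J$ with $V(J)\cap V(R)=V(J)\cap V(R')=B$. In particular, $R\in\G$ if and only if $R'\in\G$. The equivalence classes are called \emph{types}. Since $\G$ is definable in monadic second-order logic, the number of types with boundary $B$ is bounded by a function of $|B|$~\cite{Cou}.

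Suppose that $B,B_1,\dots,B_m\subseteq V(J)$, and that the graphs $(R_i,B_i)$ have interiors disjoint from each other and from $V(J)$. Replacing one $R_i$ at a time proves the \emph{composition property}: the type of $(J\cup R_1\cup\dots\cup R_m,B)$ is determined by $J$, $B$ and the types of the $(R_i,B_i)$. When $J$ has bounded size, this type is found by $O(m+1)$ look-ups in a finite table, which is part of the algorithm. The \emph{sum} of several types with a common boundary $B$ is the result of this operation when $J$ is the edgeless graph on $B$.

\smallskip\noindent\textbf{Boolean networks.}
A \emph{network} is a bipartite multigraph whose edges are called \emph{wires}. Each wire carries a bit, and each node has a predicate on the bits of its incident wires. An assignment of bits is \emph{accepted} if all the predicates hold.

\begin{theorem}[{\cite[Theorem~D.1]{OpenAI}}]\label{th:network}
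Consider networks with $O(\sigma)$ wires and maximum degree at most $\sigma^{9/10}$, whose number of nodes, description length and predicate evaluation time are $\sigma^{O(1)}$. The number of accepted assignments can be computed deterministically in time $2^{O(\sigma/\sqrt{\log\sigma})}$.
\end{theorem}

We follow the restatement of this result in~\cite[Section~2]{WW}; see also~\cite[Theorem~2.2]{KKN}. It is formulated there for the contraction of tensors with entries in $(\mathbb Z/2^{p}\mathbb Z)[V]/(V^{q})$, where $p,q=O(\sigma)$. Theorem~\ref{th:network} is the case in which all entries are $0$ or $1$, $q=1$, and $p$ is the number of wires plus one.

\section{The algorithm}

We first reduce to instances that come with a small treewidth modulator, and explain how protrusions are handled. Section~\ref{sec:branch} decomposes the graph into protrusions. Section~\ref{sec:encode} develops the encoding, and Section~\ref{sec:analysis} puts the two together.

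\smallskip\noindent\textbf{Iterative compression.}
In the following problem the solution is allowed to meet $S$.

\begin{quote}
\FC{}\\
\emph{Input:} A graph $G$, integers $\ell\leq k$, and a set $S\subseteq V(G)$ with $|S|\leq k+1$ and $\tw(G-S)\leq t$.\\
\emph{Parameter:} $k$.\\
\emph{Question:} Does $G$ have an $\F$-minor cover of size at most $\ell$?
\end{quote}

\begin{lemma}[$\star$]\label{lem:compression}
\FD{} can be solved with polynomial work and polynomially many calls to \FC{} with the same parameter $k$.
\end{lemma}

\noindent\textbf{Protrusions and menus.}
We use a variant of protrusion decompositions that records the total size of the boundaries.

\begin{definition}
An \emph{$(L,\beta)$-decomposition} of $G$ consists of a \emph{core} $P\subseteq V(G)$ with $\tw(G-P)\leq t$, and subgraphs $G_1,\dots,G_m$, called \emph{parts}. Every edge lies in some part, and every vertex outside $P$ lies in exactly one part. The boundaries $B_i=V(G_i)\cap P$ satisfy $|B_i|\leq\beta$ and $|P|+\sum_i(|B_i|+1)\leq L$.
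\end{definition}

Our $\beta$ grows with $k$, so generic protrusion replacement would be too expensive. We list instead what a part can look like after the deletion. Call $X_i\subseteq V(G_i)$ \emph{admissible} if $|X_i\setminus B_i|\leq k$ and $G_i-X_i\in\G$. A pair $(R,c)$ \emph{represents} $X_i$ if
\[
V(R)\cap B_i=B_i\setminus X_i,\qquad c=|X_i\setminus B_i|,\qquad
(R,B_i\setminus X_i)\equiv(G_i-X_i,B_i\setminus X_i).
\]
A \emph{menu} for $(G_i,B_i)$ is a list of pairs such that every pair represents some admissible set and every admissible set is represented by some pair. All graphs on a menu belong to $\G$.

\begin{lemma}[$\star$]\label{lem:menu}
For each part of an $(L,\beta)$-decomposition, one can compute in time $2^{O(\beta^2)}(n+k)^{O(1)}$ a set $I_i$ of $O(|B_i|+1)$ new vertices and a menu of at most $2^{O(\beta^2)}(k+1)$ pairs $(R,c)$, all with $V(R)\subseteq B_i\cup I_i$.
\end{lemma}

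\subsection{Branching rules}\label{sec:branch}

This subsection proves the following sparsification theorem, which does not rely on Theorem~\ref{th:network}.

\begin{theorem}\label{th:sparse}
Let $|S|\leq k+1$ and $\tw(G-S)\leq t$, and let $s$ be an integer with $4\leq s\leq k$. In time $2^{O(k\log s/s)}\cdot n^{O(1)}$ one can list sets $X_0\subseteq V(G)$, each with an $(O(s^5k),\,s^6+3t+3)$-decomposition of $G-X_0$, such that every set $X$ with $|X|\leq k$ and $\tw(G-X)\leq t$ contains one of the listed sets.
\end{theorem}

We regard $X$ as hidden and ask questions of the form ``is $v\in X$?''. Branching on the answers is cheap if almost all of them are positive. This can be arranged whenever we know a dense graph that becomes sparse when $X$ is removed.

\begin{lemma}\label{lem:dense}
Let $H$ be a graph with $e(H)>s^2M+s|V(H)|$. There is a deterministic polynomial-time adaptive strategy that asks about each vertex of $H$ once and has the following property. If $e(H-X)\leq M$, then for some $q\geq1$ fewer than $2q/s$ of the first $q$ answers are negative.
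\end{lemma}

\begin{proof}
Let $U$ be the set of vertices not yet asked about. We maintain a set $\Phi$, initially empty, and a threshold $h$, initially $|V(H)|$. While $U\neq\emptyset$, perform the first applicable step.
\begin{enumerate}
\item[(A)] If some $v\in U$ has at least $h$ neighbors in $\Phi$, ask about $v$.
\item[(B)] If some $v\in U$ has at least $sh$ neighbors in $U$, ask about $v$, and add it to $\Phi$ if $v\notin X$.
\item[(C)] Decrease $h$ by one.
\end{enumerate}
Step (A) always applies when $h=0$, so the process ends. At all times, each vertex of $U$ has at most $h$ neighbors in $\Phi$ and fewer than $s(h+1)$ neighbors in $U$. Indeed, $\Phi$ grows only when (A) does not apply, and $h$ drops only when neither (A) nor (B) applies.

Let $h(v)$ be the threshold when $v$ is asked about, and put $\Sigma=\sum_v h(v)$. Counting each edge at its earlier end gives $e(H)\leq s(\Sigma+|V(H)|)$.

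A vertex $v\notin X$ treated by (A) has at least $h(v)$ earlier neighbors outside $X$. The thresholds of these vertices therefore sum to at most $M$. A vertex $v\notin X$ treated by (B) enters $\Phi$ and has at least $sh(v)$ later neighbors. By the invariant, at most $\Sigma$ edges have their earlier end in $\Phi$. Hence
\[
\sum_{v\notin X}h(v)\leq M+\Sigma/s.
\]

Suppose that in every nonempty prefix at least a $2/s$ fraction of the answers is negative. For each $j\geq1$ the vertices with $h(v)\geq j$ form a prefix. Summing over $j$ gives $\sum_{v\notin X}h(v)\geq2\Sigma/s$. Thus $\Sigma\leq sM$ and $e(H)\leq s^2M+s|V(H)|$, a contradiction.
\end{proof}

\begin{branching}\label{br:dense}
Let $H$ be a graph with $V(H)\subseteq V(G)$ and $e(H)>s^2M+s|V(H)|$. Follow the strategy of Lemma~\ref{lem:dense}, branching on each answer, until the fraction of negative answers first falls below $2/s$. Then delete the vertices with a positive answer. If this never happens, abandon the branch.
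\end{branching}

To find suitable graphs $H$, fix a rooted binary tree decomposition of $G-S$ of width at most $t$. A \emph{link} of a pair $\{u,v\}\subseteq S$ is a connected vertex set of $G-S$ that contains a neighbor of $u$ and a neighbor of $v$. The nodes whose bags meet a link form a subtree, whose root is the \emph{top} of the link.

The procedure \textsc{Mark} is given a capacity for each pair and starts with no marked nodes. A pair is \emph{open} if it has received fewer links than its capacity, and \emph{full} otherwise. A link is \emph{free} if it avoids the bags of all marked nodes. While some open pair has a free link, \textsc{Mark} chooses such a pair and link with the deepest possible top, gives the link to the pair, and marks the top. Ties are broken by a fixed rule that depends only on the marked nodes and the open pairs. At the end, every pair that has a free link is full.

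\begin{lemma}[$\star$]\label{lem:mark}
\textsc{Mark} can be run in polynomial time, and the links it chooses are pairwise disjoint.
\end{lemma}

We can now describe the procedure \textsc{Sparsify}. A deleted vertex is put into $X_0$ and removed from all current graphs and sets. The constant $c_1$ is fixed in Claim~\ref{cl:second}.

\begin{enumerate}
\item[(a)] Run \textsc{Mark} with all capacities equal to $1$. Let $H$ be the graph on $S$ whose edges are the full pairs. If Branching Rule~\ref{br:dense} applies to $H$ with $M_1=(t+1)(k+1)$, apply it and repeat (a) from the start.

\item[(b)] Branch over all functions $f\colon E(H)\to\mathbb Z_{\geq0}$ with $\sum_e f(e)\leq k/s$. Run \textsc{Mark} afresh, with capacity $s(f(e)+1)$ for $e\in E(H)$ and capacity $0$ for other pairs. Apply Lemma~\ref{lem:lca}(a) in $G-S$ to the nodes marked in this run or in the last run of (a). Call the resulting set $Y$, and put $P=S\cup Y$.

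\item[(c)] Let $H'$ be the graph on $P$ in which two vertices are adjacent if they are adjacent in $G$ or have neighbors in a common component of $G-P$. Apply Branching Rule~\ref{br:dense} to $H'$ with $M_2=c_1s^3k$ for as long as it applies.

\item[(d)] Let $A$ be the set of vertices of degree at least $s^6$ in $H'$. Branch over all subsets of $A$, and delete the chosen subset.

\item[(e)] Assign each component of $G-P$ that has a neighbor in $P\setminus A$ to one such neighbor, and group together the components assigned to the same vertex. Group the other components by their neighborhoods. Each group, with its neighbors and its incident edges, is a part. Each edge of $G[P]$ is a further part. Output $X_0$ and this decomposition if it meets the bounds of Theorem~\ref{th:sparse}.
\end{enumerate}
A branch is also abandoned once its applications of Branching Rule~\ref{br:dense} have together used more than $2k$ questions or more than $4k/s$ negative answers.

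\begin{proof}[Proof of Theorem~\ref{th:sparse}]
When (a) ends we have $e(H)=O(s^2k)$. The run in (b) chooses at most $s\cdot e(H)+k$ links, so $|P|=O(s^3k)$. When (c) ends we have $e(H')=O(s^5k)$, so $|A|=O(k/s)$.

A branch is determined by its sequence of answers, the function $f$, and the subset of $A$. The number of functions $f$ is $\binom{e(H)+\lfloor k/s\rfloor}{\lfloor k/s\rfloor}$. By the estimate $\sum_{i\leq j}\binom mi\leq(3m/j)^j$ for $1\leq j\leq m$, each of the three has $2^{O(k\log s/s)}$ possibilities. Each branch takes polynomial time, which proves the time bound.

Now fix $X$ with $|X|\leq k$ and $\tw(G-X)\leq t$. We follow the branch that answers all questions truthfully, takes the function $f$ of Claim~\ref{cl:near}, and deletes $X\cap A$ in (d). It deletes only vertices of $X$, so the graph $G-X$ never changes. We must show that this branch produces an output.

\begin{claim}\label{cl:first}
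In every execution of (a), $e(H-X)\leq M_1$.
\end{claim}
\begin{proofof}
The chosen links are disjoint, so at most $k$ of them meet $X$. For each edge of $H-X$ whose link avoids $X$, contract the link into one end of the edge. These edges then belong to a minor of $G-X$ on $S\setminus X$, so there are at most $t(k+1)$ of them.
\end{proofof}

\begin{claim}\label{cl:near}
For some $f$ in (b), every component $K$ of $G-P$ satisfies $|N(K)\setminus X|\leq3t+3$.
\end{claim}
\begin{proofof}
Consider a modified run of \textsc{Mark} that starts with $f=0$. Whenever a pair $e\in E(H)$ reaches its capacity and all its links meet $X$, we immediately increase $f(e)$ by one. At the end, $e$ has at least $sf(e)$ links that meet $X$. A pair stays open in this run until it reaches its final capacity. Hence the ordinary run with the final $f$ makes the same choices. Its links are disjoint, so $\sum_e f(e)\leq k/s$. Moreover, each full pair in $E(H)$ has received a link that avoids $X$.

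Let $u,v\in N(K)\cap S$ be distinct. Then $K$ is a link of $\{u,v\}$ that is free at the end of both runs. The run in (a) shows that $uv\in E(H)$, and the run in (b) then supplies a link of this pair that avoids $X$. The links supplied for different pairs are disjoint. Thus $G-X$ has a complete minor on $(N(K)\cap S)\setminus X$, and this set has at most $t+1$ vertices. By Lemma~\ref{lem:lca}(a), $K$ has at most $2t+2$ neighbors in $Y$.
\end{proofof}

Steps (c) and (d) delete only vertices of $P$, so they do not change the components of $G-P$.

\begin{claim}\label{cl:second}
The components $K$ of $G-P$ give $O(s^3k)$ distinct sets $N(K)\setminus X$. If $c_1$ is large enough in terms of $t$, then $e(H'-X)\leq M_2$.
\end{claim}
\begin{proofof}
At most $k$ components meet $X$. The others are components of $(G-X)-(P\setminus X)$, so Lemma~\ref{lem:lca}(b), applied to $G-X$, gives the first statement. An edge of $H'-X$ is either one of the at most $t|P|$ edges of $G[P\setminus X]$, or a pair inside some set $N(K)\setminus X$. These sets have bounded size by Claim~\ref{cl:near}.
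\end{proofof}

By Claims~\ref{cl:first} and~\ref{cl:second} and Lemma~\ref{lem:dense}, every application of Branching Rule~\ref{br:dense} on our branch is completed. If these applications use $q$ questions in total, then at most $2q/s\leq q/2$ answers are negative. Each positive answer deletes a new vertex of $X$. Hence $q\leq2k$, at most $4k/s$ answers are negative, and the branch is not abandoned.

It remains to check (e). The group assigned to $v\in P\setminus A$ has its boundary inside the closed neighborhood of $v$ in $H'$, which has at most $s^6$ vertices. The total size of these boundaries is at most $2e(H')+|P|$. Any other component $K$ has $N(K)\subseteq A\setminus X$ after step (d). By Claims~\ref{cl:near} and~\ref{cl:second}, these components form $O(s^3k)$ groups with boundaries of size at most $3t+3$. Finally, $G[P]$ has at most $e(H')$ edges, and $G-P$ is a subgraph of $G-S$. So we obtain an $(O(s^5k),s^6+3t+3)$-decomposition.
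\end{proof}

\subsection{Reduction to Boolean networks}\label{sec:encode}

Our encodings have many variables, few of which are true. Each variable $x$ has a positive integer \emph{weight} $w(x)$, which should be read as the number of bits paid for making it true. The weight of an assignment is the total weight of its true variables. The \emph{mass} of a set of variables is $\sum_x2^{-w(x)}$.

\begin{definition}
Fix a constant $d$. A \emph{$\sigma$-system} consists of weighted Boolean variables and constraints such that:
\begin{enumerate}
\item[(i)] the number of variables, the number of constraints and the description length are at most $\sigma^d$;
\item[(ii)] each constraint is a predicate, computable in time $\sigma^d$, of the values of at most $d\log\sigma$ linear forms in the variables, with coefficients in $\{0,\dots,\sigma\}$;
\item[(iii)] each variable occurs in at most $d$ constraints;
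\item[(iv)] the total mass is at most $\sigma$.
\end{enumerate}
\end{definition}

\begin{lemma}[$\star$]\label{lem:system}
For fixed $d$, there is a deterministic algorithm with running time $2^{O(\sigma/\sqrt{\log\sigma})}$ that accepts every $\sigma$-system with a satisfying assignment of weight at most $\sigma$, and rejects every unsatisfiable $\sigma$-system.
\end{lemma}

The proof is a weighted version of the subset-index encoding used in~\cite[Section~4]{WW}, where it is attributed to~\cite[Appendix~D.3]{OpenAI}. Unequal weights matter in the next lemma, which lets us pay little for the many small pieces of a decomposition and more for the few large ones.

\begin{lemma}\label{lem:certificate}
Let $\Gamma$ be a graph with at most $\nu$ vertices and at most $\nu\log\nu$ edges, where $\nu\geq4$. Let $x_a$ be a Boolean variable for each vertex or edge $a$ of $\Gamma$. In time $\nu^{O(1)}$ one can construct weighted auxiliary variables of mass at most $\nu+1$, and constraints, with the following properties.
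\begin{enumerate}
\item[(a)] Each constraint is a predicate of $O(\log\nu)$ sums of variables, computable in time $\nu^{O(1)}$. Each variable occurs in $O(1)$ constraints.
\item[(b)] In every satisfying assignment, the vertices and edges $a$ with $x_a=1$ form a graph in $\G$.
\item[(c)] For every subgraph $W\in\G$ of $\Gamma$, the indicator vector of $W$ extends to a satisfying assignment in which the true auxiliary variables have total weight $O(\nu(\log\log\nu)^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\lambda=\lceil\log\nu\rceil$ and $\mu=\lceil\log\lambda\rceil$. A \emph{record} consists of
\begin{itemize}
\item a \emph{level} $j\in\{0,\dots,\lambda\}$;
\item disjoint sets $Z,B\subseteq V(\Gamma)$ with $1\leq|Z|\leq2t+2$ and $|B|\leq4t+4$, where $B$ is called its \emph{boundary};
\item a set $E$ of edges of $\Gamma[Z\cup B]$;
\item a family of \emph{requested} nonempty sets $B'\subseteq Z\cup B$ with $|B'|\leq4t+4$, and for each of them one \emph{requested type} with boundary $B'$.
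\end{itemize}
Attach graphs of the requested types to the graph $(Z\cup B,E)$ and take $B$ as the boundary. By the composition property the resulting type is well defined. We call it the \emph{output} of the record.

There is one auxiliary variable per record, and the record is \emph{chosen} if this variable is true. A record is determined by its level, the set $Z\cup B$, and one of $O(1)$ further possibilities. So there are $\nu^{O(1)}$ records. The constraints are as follows.
\begin{enumerate}
\item[(C1)] For each vertex $v$, the number of chosen records with $v\in Z$ equals $x_v$. For each edge $e$, the number of chosen records with $e\in E$ equals $x_e$.
\item[(C2)] For each nonempty set $B'$ of at most $4t+4$ vertices, call the chosen records with boundary $B'$ its \emph{suppliers}. If there are none, no chosen record requests $B'$. Otherwise exactly one chosen record requests $B'$, its level exceeds the levels of all suppliers, and the type it requests is the sum of their outputs.
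\item[(C3)] The outputs of the chosen records with empty boundary sum to the type of a graph in $\G$.
\end{enumerate}
To evaluate (C2) for one set $B'$, or (C3), it suffices to count the supplying and the requesting records of each level and type. These are $O(\lambda)$ sums. Each record occurs in $O(1)$ constraints, so (a) holds.

\smallskip\noindent\emph{Weights.}
Call a vertex \emph{heavy} if its degree in $\Gamma$ exceeds $\lambda^3$. There are at most $2\nu/\lambda^2$ heavy vertices. A record of level $j$ is \emph{local} if there is a vertex $z$ from which each vertex of $Z\cup B$ can be reached by a path of length at most $2^{j+1}$ that has no heavy vertex except possibly the last.

At most $(\lambda^3+1)^{2^{j+1}}$ vertices can be reached in this way from a given $z$, and $|Z\cup B|\leq6t+6$. We can therefore fix an integer constant $b$ such that there are at most $\nu\,2^{(b-1)2^j\mu}$ local records of level $j$, and at most $2^{b\lambda}$ records altogether. A local record of level $j$ gets weight $b\min(2^j\mu,\lambda)$. Every other record gets weight $b\lambda$. The mass is at most $1+\sum_{j\geq0}\nu\,2^{-2^j\mu}\leq\nu+1$.

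\smallskip\noindent\emph{Proof of (b).}
Define the parent of a chosen record with nonempty boundary to be the chosen record that requests this boundary. Levels increase towards parents, so we obtain a forest whose roots are the chosen records with empty boundary. By (C1), the sets $Z$ of the chosen records are pairwise disjoint. By induction from the roots, the boundary of a record is covered by the sets $Z$ of its proper ancestors.

For a chosen record $\rho$, let $W_\rho$ be the union of the graphs $(Z\cup B,E)$ over $\rho$ and its descendants, and give it the boundary of $\rho$. Its interior is exactly the union of the sets $Z$ in the subtree of $\rho$. Consequently, the graphs of the children of $\rho$ have interiors disjoint from each other and from the set $Z\cup B$ of $\rho$. By (C2), the composition property and induction from the leaves, the type of $W_\rho$ is the output of $\rho$. By (C1), the vertices and edges with $x_a=1$ form the disjoint union of the graphs $W_\rho$ over all roots. This union is in $\G$ by (C3).

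\smallskip\noindent\emph{Proof of (c).}
In this part, neighborhoods are taken in $W$. We build a forest of \emph{pieces}, which are connected sets $K$ with $|N(K)|\leq4t+4$. The roots are the components of $W$. Given a piece $K$, let $C_1$ and $C_2$ be balanced separators in $W$ for $K$ and $N(K)$, respectively. Put $Z_K=K\cap(C_1\cup C_2)$. The children of $K$ are the components of $W[K\setminus Z_K]$.

A child $K'$ avoids $C_1$, so $|K'|\leq|K|/2$. In particular $Z_K\neq\emptyset$. A neighbor of $K'$ outside $C_1\cup C_2$ belongs to $N(K)$ and to the component of $W-C_2$ that contains $K'$. Hence $|N(K')|\leq2t+2+|N(K)|/2\leq4t+4$, as required.

Let $W_K$ be the graph on $K\cup N(K)$ formed by the edges of $W$ with an end in $K$, with boundary $N(K)$. For each piece $K$ we choose one record. It has level $\lfloor\log|K|\rfloor$, and $Z=Z_K$ and $B=N(K)$. Its set $E$ consists of the edges of $W$ with one end in $Z$ and the other in $Z\cup B$. It requests each set $B'$ that is the neighborhood of a child, and the requested type is the sum of the types of the $W_{K'}$ over the children $K'$ with $N(K')=B'$.

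The graph $W_K$ is the edge-disjoint union of $(Z\cup B,E)$ and the graphs $W_{K'}$ of its children. So the output of the record is the type of $W_K$, and (C1) and (C3) hold. For (C2), let $K'$ be a child of $K$. Since $K$ is connected, $N(K')$ meets $Z_K$. The rest of $N(K')$ lies in the sets $Z$ of proper ancestors of $K$. Thus $K$ is the deepest piece whose set $Z$ meets $N(K')$. It follows that pieces with the same nonempty neighborhood have the same parent. Children have smaller levels than their parent, so (C2) holds.

Finally we add up the weights. Pieces of the same level are disjoint. So at most $\nu/2^j$ pieces have level $j$, and each vertex lies in at most $\lambda+1$ pieces. The pieces that contain a heavy vertex contribute at most $(2\nu/\lambda^2)(\lambda+1)\,b\lambda=O(\nu)$. Any other piece of level $j$ is connected and has fewer than $2^{j+1}$ vertices, so its record is local. These records contribute at most
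\[
\sum_{j\geq0}\frac{\nu}{2^j}\,b\min(2^j\mu,\lambda)
\leq\sum_{j<\mu}b\nu\mu+\sum_{j\geq\mu}\frac{b\nu\lambda}{2^j}
\leq b\nu\mu^2+2b\nu.\qedhere
\]
\end{proof}

\subsection{Algorithm and complexity analysis}\label{sec:analysis}

The algorithm for \FC{} runs \textsc{Sparsify}, computes the menus for each of its outputs, and tests one $\sigma$-system per output. It answers yes if one of these systems is accepted.

\begin{reminder}{Theorem~\ref{th:main}}
If $\F$ contains a planar graph, then \FD{} can be solved deterministically in time $2^{O(k(\log\log k)^2/(\log k)^{1/12})}\cdot n^{O(1)}$.
\end{reminder}

\begin{proof}
By Lemma~\ref{lem:compression} it suffices to solve an instance $(G,S,k,\ell)$ of \FC{}. If $k$ is below a constant that depends on $\F$, then $G$ has bounded treewidth and Courcelle's theorem~\cite{Cou} applies. So assume that $k$ is large.

Apply Theorem~\ref{th:sparse} with $s=\lceil(\log k)^{1/12}\rceil$. The instance is positive if and only if, for some listed $X_0$, the graph $G'=G-X_0$ has an $\F$-minor cover of size at most $\ell'=\ell-|X_0|$. Fix one $X_0$ with $\ell'\geq0$ and its $(L,\beta)$-decomposition. We have $L=O(s^5k)$ and $\beta=O(s^6)=O(\sqrt{\log k})$. In particular, the menus of Lemma~\ref{lem:menu} have size $k^{O(1)}$.

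Take the sets $I_i$ pairwise disjoint, and let $\Gamma_i$ be the complete graph on $B_i\cup I_i$. Let $\Gamma$ be the union of the $\Gamma_i$ and the vertex set $P$. For some $\nu=\Theta(s^5k)$, the graph $\Gamma$ has at most $\nu$ vertices, and $\sum_i e(\Gamma_i)=O(\nu\beta)\leq\nu\log\nu$.

We start with the variables and constraints of Lemma~\ref{lem:certificate} for $\Gamma$. We add a variable $y_{i,a}$ for each vertex or edge $a$ of $\Gamma_i$, and a variable $z_{i,c}$ for each $c\in\{0,\dots,k\}$. The additional constraints are these.
\begin{enumerate}
\item[(D1)] For each $i$: we have $\sum_c z_{i,c}=1$, and the elements $a$ with $y_{i,a}=1$ form a graph $R_i$ such that $(R_i,\sum_c c\,z_{i,c})$ is on the menu of $G_i$.
\item[(D2)] For each vertex $v$: we have $\sum_i y_{i,v}=m_vx_v$, where $m_v$ is the number of graphs $\Gamma_i$ that contain $v$. Equivalently, every $y_{i,v}$ equals $x_v$.
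\item[(D3)] For each edge $e$: we have $x_e=1$ if and only if $\sum_i y_{i,e}\geq1$.
\item[(D4)] $|P|-\sum_{v\in P}x_v+\sum_{i,c}c\,z_{i,c}\leq\ell'$.
\end{enumerate}
The $O(\nu)$ variables $x_v$ and $y_{i,v}$ get weight $1$. The $O(\nu\log\nu)$ variables $x_e$ and $y_{i,e}$ get weight $\lceil\log\log\nu\rceil$. The variable $z_{i,c}$ gets weight $c+1$. The total mass is $O(\nu)$, and each variable occurs in $O(1)$ constraints. A constraint (D1) reads $O(\beta^2)=O(\log k)$ linear forms, and (D2)--(D4) read two each. Hence, for a suitable constant $d$, we have a $\sigma$-system with $\sigma=\lceil c_2\nu(\log\log\nu)^2\rceil$, where $c_2$ is a large constant.

\begin{claim}\label{cl:equiv}
If the system is satisfiable, then $G'$ has an $\F$-minor cover of size at most $\ell'$. If $G'$ has such a cover, then the system has a satisfying assignment of weight at most $\sigma$.
\end{claim}
\begin{proofof}
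Given a satisfying assignment, let $X_i$ be a set represented by the pair selected in (D1). Put $X=\{v\in P:x_v=0\}\cup\bigcup_iX_i$. By (D2) we have $X\cap V(G_i)=X_i$, and by (D4) we have $|X|\leq\ell'$. The variables $x_a$ describe the union $W$ of the graphs $R_i$ and the vertex set $P\setminus X$. By Lemma~\ref{lem:certificate}(b), $W\in\G$. The graph $W$ arises from $G'-X$ by replacing each $G_i-X_i$ with an equivalent boundaried graph. Hence $G'-X\in\G$.

Conversely, let $X$ be a cover of size at most $\ell'$. Each set $X\cap V(G_i)$ is admissible, so some pair $(R_i,c_i)$ on the menu represents it. These pairs and $X\cap P$ determine values of the variables $x$, $y$ and $z$ that satisfy (D1)--(D4). The same replacement shows that the graph $W$ they describe is in $\G$, so Lemma~\ref{lem:certificate}(c) completes the assignment. Each $R_i$ is in $\G$ and therefore has $O(|B_i|+1)$ edges. Thus only $O(\nu)$ edge variables are true. The true variables $z_{i,c}$ weigh at most $k+L$ in total. The whole assignment has weight $O(\nu(\log\log\nu)^2)$, which is at most $\sigma$ if $c_2$ is large enough.
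\end{proofof}

By Claim~\ref{cl:equiv}, the algorithm of Lemma~\ref{lem:system} decides the instance $(G',\ell')$. Over all listed sets $X_0$, the running time is $n^{O(1)}$ times $2$ to the power
\[
O\!\left(\frac{k\log s}{s}+\frac{s^5k(\log\log k)^2}{\sqrt{\log k}}\right)
=O\!\left(\frac{k(\log\log k)^2}{(\log k)^{1/12}}\right).\qedhere
\]
\end{proof}

\section{Conclusion and open problems}

Given the network contraction theorem, single-exponential time is not optimal for \KD{}, nor for any \FD{} problem with a planar graph in $\F$. The gain is asymptotic and the constants are very large. The challenge raised in~\cite{KPP} of finding a simple algorithm with a small base thus keeps its practical interest.

The exponent $1/12$ comes from the factor $s^5$ in Theorem~\ref{th:sparse}, which we have not tried to optimize. Can one reach time $2^{k(\log\log k)^{O(1)}/\sqrt{\log k}}\cdot n^{O(1)}$, as for \textsc{$d$-Hitting Set}~\cite{KPSXZ}?

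Our networks have nodes of large degree. We do not know whether an arbitrary $2^{o(n)}$ algorithm for \textsc{3-SAT} would already give a $2^{o(k)}\cdot n^{O(1)}$ algorithm for \KD{}. Finally, both the sparsification and the certificate depend on bounded treewidth, so families without a planar graph need other ideas.

\appendix

\section{Deferred proofs of Lemmas~\ref{lem:lca} and~\ref{lem:compression}}

\begin{proof}[Proof of Lemma~\ref{lem:lca}]
(a) Close the given set of nodes under least common ancestors. The closure has at most $2m$ nodes, and we let $Y$ be the union of their bags. Removing the closure from the binary tree leaves at most $4m+1$ subtrees, each adjacent to at most two nodes of the closure. A vertex outside $Y$ occurs in the bags of exactly one subtree, and this defines the sets $Q$. A vertex of $N(Q)$ occurs in the subtree of $Q$ and belongs to $Y$. It therefore lies in one of the at most two adjacent bags.

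(b) Choose a bag for each vertex of $A$ and apply (a), so that $A\subseteq Y$. At most $|Y|$ components of $R-A$ meet $Y$. Any other component lies in a single set $Q$, and its neighborhood is one of the at most $2^{2t+2}$ subsets of $N(Q)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compression}]
Insert the vertices of the input graph one at a time, and maintain a cover $X$ of size at most $k$ for the current graph $G$. When $v$ is inserted, $S=X\cup\{v\}$ satisfies $|S|\leq k+1$ and $\tw(G-S)\leq t$. Query the instance $(G,S,k,k)$. If it is negative, then so is the input, because $\G$ is closed under subgraphs.

Otherwise we recover a cover by self-reduction. If $(G,S,k,\ell)$ is positive and $G\notin\G$, then $(G-u,S\setminus\{u\},k,\ell-1)$ is positive for some vertex $u$. We find such a vertex with at most $n$ queries, put it into the cover, and continue.
\end{proof}

\section{Deferred proof of Lemma~\ref{lem:menu}}

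\begin{claim}\label{cl:shrink}
Given $(R,B)$ with $R\in\G$, one can compute in polynomial time an equivalent boundaried graph with $O(|B|+1)$ vertices.
\end{claim}
\begin{proofof}
Choose a bag for each vertex of $B$ and apply Lemma~\ref{lem:lca}(a), so that $B\subseteq Y$. For each set $Q$, consider the graph on $Q\cup N(Q)$ formed by the edges with an end in $Q$, with boundary $N(Q)$. It has a tree decomposition whose bags all contain $N(Q)$ and have at most $3t+3$ vertices. Its type can therefore be computed bottom-up from the finite table. Replace this graph by a fixed representative of its type, which has constant size. By the composition property these $O(|B|+1)$ replacements preserve the type of $(R,B)$.
\end{proofof}

\begin{proof}[Proof of Lemma~\ref{lem:menu}]
Take a rooted binary tree decomposition of $G_i-B_i$ of width at most $t$, with an empty root bag, and add $B_i$ to every bag. Write $\chi(\alpha)$ for the bag of a node $\alpha$, and $G^\alpha$ for the subgraph of $G_i$ induced by the bags at or below $\alpha$. We compute a menu for each $(G^\alpha,\chi(\alpha))$, from the leaves upwards.

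At $\alpha$, try every set $D\subseteq\chi(\alpha)$ and every choice of one pair $(R_\gamma,c_\gamma)$ from the menu of each child $\gamma$. Put $D_\gamma=\chi(\gamma)\setminus V(R_\gamma)$, and require that $D_\gamma$ and $D$ agree on $\chi(\alpha)\cap\chi(\gamma)$. Give the interiors of the $R_\gamma$ fresh names and form
\[
R=G_i[\chi(\alpha)\setminus D]\cup\bigcup_\gamma R_\gamma,
\qquad
c=\sum_\gamma\bigl(c_\gamma+|D_\gamma\setminus\chi(\alpha)|\bigr).
\]
Discard the pair if $R\notin\G$ or $c>k$. Otherwise shrink $(R,\chi(\alpha)\setminus D)$ by Claim~\ref{cl:shrink}, rename its interior into a fixed set $I_i$ of $O(|B_i|+1)$ vertices, and store the pair unless it is already present.

By the composition property, $(R,c)$ represents the union of $D$ and the sets represented by the pairs $(R_\gamma,c_\gamma)$. This union is admissible exactly when the pair is kept. Conversely, an admissible set at $\alpha$ restricts to an admissible set at each child, since $\G$ is closed under subgraphs. By induction it is represented by one of the pairs we try.

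All stored graphs have their vertices in $\chi(\alpha)\cup I_i$. So each menu has at most $2^{O(\beta^2)}(k+1)$ pairs, and the time bound follows. The menu at the root is the one required.
\end{proof}

\section{Deferred proof of Lemma~\ref{lem:mark}}

\begin{proof}
For a node $\alpha$, consider the vertices of $G-S$ that occur only in bags at or below $\alpha$ and in no marked bag. A pair has a free link with top at or below $\alpha$ exactly when some component of the graph induced by these vertices is a link of the pair. Scanning the nodes by decreasing depth thus finds the next link in polynomial time.

Suppose that $K$ is chosen before $K'$ and that they intersect. Then their tops have a common descendant. The link $K'$ was already available when $K$ was chosen, so its top is not deeper than the top of $K$. Hence the top of $K$ lies on the path from the top of $K'$ to a node whose bag meets $K\cap K'$. Every bag on this path meets $K'$. So $K'$ ceased to be free when $K$ was chosen, a contradiction. The links are therefore disjoint, and there are at most $n$ iterations.
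\end{proof}

\section{Deferred proof of Lemma~\ref{lem:system}}

\begin{proof}
We may assume that $\sigma$ is large. Lower every weight that exceeds $\lceil d\log\sigma\rceil$ to this value. No assignment becomes heavier, and the mass is now at most $\sigma+1$. Put $\theta=\sigma^{3/4}$.

\smallskip\noindent\emph{Naming subsets.}
For a set $V$ of variables and an integer $u\geq0$, let $\mathcal A(V,u)$ be the family of subsets of $V$ of weight exactly $u$. We have $|\mathcal A(V,u)|\,2^{-u}\leq\prod_{x\in V}(1+2^{-w(x)})$. Also, each member has at most $u$ elements. So if the family is nonempty, then
\begin{equation}\label{eq:names}
\log|\mathcal A(V,u)|\leq u+2\,\mathrm{mass}(V)
\qquad\text{and}\qquad
\log|\mathcal A(V,u)|\leq u\log(\sigma^d+1).
\end{equation}
We name a member by its lexicographic rank, using $\lceil\log|\mathcal A(V,u)|\rceil$ bits. A name can be decoded in polynomial time, by counting with dynamic programming the subsets of each suffix of $V$ that have each possible weight.

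\smallskip\noindent\emph{Plans.}
Fix an order of the variables and an order of the constraints. A \emph{plan} cuts each order into at most $2d\sigma^{1/4}+1$ intervals. For a variable interval $g$ and a constraint interval $h$, let $V_{gh}$ be the set of variables of $g$ that occur in a constraint of $h$. The plan also specifies nonnegative integers $u_g$ and $u_{gh}$ such that all the families $\mathcal A(g,u_g)$ and $\mathcal A(V_{gh},u_{gh})$ are nonempty, and
\begin{equation}\label{eq:plan}
\sum_g u_g\leq\sigma,\qquad u_g\leq\theta,\qquad \sum_h u_{gh}\leq d\,u_g,\qquad
\sum_g u_{gh}\leq\theta\ \text{ whenever }|h|>1.
\end{equation}
There are $2^{O(\sqrt\sigma\log\sigma)}$ plans, and we try them all. An assignment \emph{fits} a plan if its true variables in $g$ and in $V_{gh}$ weigh exactly $u_g$ and $u_{gh}$, for all $g$ and $h$.

Every assignment of weight at most $\sigma$ fits some plan. To see this, let the \emph{load} of a variable be its weight if it is true, and $0$ otherwise. Let the load of a constraint be the total load of its variables. Each of the two orders has total load at most $d\sigma$. Cut each order greedily into maximal intervals of load at most $\theta$, where an element of larger load forms an interval by itself. Such an element must be a constraint, because the weights were capped. Two consecutive intervals have total load greater than $\theta$, which bounds the number of intervals. The loads of the sets $g$ and $V_{gh}$ then satisfy~\eqref{eq:plan}.

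\smallskip\noindent\emph{The network of a plan.}
One side has a node for each variable interval $g$. The other side has a node for each constraint interval $h$, and a private node $g^*$ for each $g$. The wires come in bundles.
\begin{itemize}
\item The bundle between $g$ and $g^*$ names a set $T_g\in\mathcal A(g,u_g)$, understood as the set of true variables of $g$.
\item If $|h|>1$, the bundle between $g$ and $h$ names a member of $\mathcal A(V_{gh},u_{gh})$, understood as $T_g\cap V_{gh}$.
\item If $h$ is a single constraint, the bundle between $g$ and $h$ gives in binary the contribution of $T_g$ to each linear form of that constraint. This takes $O(\log^2\sigma)$ wires.
\end{itemize}
Every node rejects invalid names and out-of-range values. Beyond this, $g^*$ checks nothing. The node $g$ checks that all its bundles agree with $T_g$. The node $h$ computes the linear forms of its constraints from its bundles and checks these constraints. All predicates take time $\sigma^{O(1)}$.

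If the network has an accepted assignment, then making exactly the variables of $\bigcup_gT_g$ true satisfies the system. Conversely, a satisfying assignment that fits the plan yields an accepted assignment of the network.

\smallskip\noindent\emph{Size of the network.}
There are $O(\sqrt\sigma)$ bundles, and each variable belongs to at most $d$ of the sets $V_{gh}$. By~\eqref{eq:plan} and the first bound in~\eqref{eq:names}, the number of wires is at most
\[
(d+1)\bigl(\sigma+2(\sigma+1)\bigr)+O(\sqrt\sigma\log^2\sigma)=O(\sigma).
\]
By~\eqref{eq:plan} and the second bound in~\eqref{eq:names}, each node has degree $O(\theta\log\sigma+\sigma^{1/4}\log^2\sigma)$, which is at most $\sigma^{9/10}$ for large $\sigma$. Theorem~\ref{th:network} therefore applies. We accept if the network of some plan has an accepted assignment. The total time is $2^{O(\sqrt\sigma\log\sigma)}\cdot2^{O(\sigma/\sqrt{\log\sigma})}=2^{O(\sigma/\sqrt{\log\sigma})}$.
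\end{proof}

\end{document}
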